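\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{\textbf{Calder\'on-Zygmund estimates for optimal transport on bounded Lipschitz domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the higher integrability of the displacement in optimal transport for the cost $|x-y|^p$, $1<p<\infty$. Let $\m$ be a probability measure with a positive continuous density on the closure of a bounded convex or $C^1$ domain. For arbitrary probability measures $\mu,\nu$ and every finite $q>p$, we bound the $L^q$ norm of the displacement of a $p$-optimal coupling by a constant times $W_q(\mu,\m)+W_q(\nu,\m)$. On Lipschitz domains the bound holds in a restricted range of $q$, which is sharp for $p=2$ in dimensions two and three. As an application, in dimensions $d\ge3$ every moment of the displacement in the random bipartite matching problem is of the order of the interparticle distance. This proves a conjecture of D'Achille, Mattesini and Trevisan for all $p>1$. It was previously known on the torus and up to logarithmic factors. The proof adapts a scheme from stochastic homogenization, which combines a Lipschitz \emph{minimal radius} with a real-variable argument.

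\smallskip\noindent
\textbf{Key words:} Optimal transport; Calder\'on-Zygmund estimates; random matching; minimal radius; Lipschitz domains.
\end{abstract}

\section{Introduction}

\subsection{Motivation and basic ideas}\label{sub:1.1}

Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent uniform points in the unit cube of $\R^d$, with $d,n\ge2$. Let $\sigma$ be a permutation minimizing $\sum_i|X_i-Y_{\sigma(i)}|^p$. The size of the minimum has been studied extensively since the work of M. Ajtai, J. Koml\'os and G. Tusn\'ady \cite{AKT}. The $p$-mean of the edge lengths is of order
\begin{equation}\label{rn}
r_n:=\begin{cases}(\ln n/n)^{1/2},& d=2;\\ n^{-1/d},& d\ge3,\end{cases}
\end{equation}
and the expected cost has a limit after rescaling (see \cite{Ledoux,AST,GT,AGGT}).

Much less is known about the minimizer. M. D'Achille, F. Mattesini and D. Trevisan \cite[Conjecture 1.1]{DMT} conjectured that for $d\ge3$ every moment of the displacement is of the order of the interparticle distance. Writing $\langle\cdot\rangle$ for the expectation, this means
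\begin{equation}\label{conj}
\Big\langle\frac1n\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^q\Big\rangle\lesssim n^{-q/d}\qquad\text{for every }q>p.
\end{equation}
The difficulty is that $\sigma$ is selected with the exponent $p$ and then tested with a larger one. Recently M. Goldman, L. Koch and D. Trevisan \cite{GKT} proved \eqref{conj} on the torus, up to logarithmic factors.

We derive \eqref{conj} from a deterministic inequality. Throughout the paper, $\Omega\subset\R^d$ is a bounded Lipschitz domain with $d\ge2$. That is, $\Omega$ is open and connected, and near each boundary point it is, in suitable orthonormal coordinates, the region above the graph of an $M_0$-Lipschitz function. It is a $C^1$ domain if these functions are $C^1$. We fix a probability measure
\[
\m=\rho\,dx\quad\text{on }\Omega,\qquad \rho\in C(\Ob),\quad \min_{\Ob}\rho>0 .
\]
For probability measures $\mu,\nu$ on $\Ob$, let $W_p^p(\mu,\nu)$ be the minimum of $\int|x-y|^pd\pi$ over all couplings $\pi$ of $\mu$ and $\nu$. A minimizer is called \emph{$p$-optimal}.

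The following heuristic shows what to expect. Suppose that $\mu$ and $\nu$ are the images of $\m$ under small smooth displacements $\xi_1$ and $\xi_2$. To leading order, the optimal displacement is $j=|\nabla u|^{p'-2}\nabla u$, where $p'=p/(p-1)$ and
\begin{equation}\label{linear}
\nabla\cdot(\rho j)=\nabla\cdot\big(\rho(\xi_2-\xi_1)\big)\quad\text{in }\Omega,
\end{equation}
with no flux through $\partial\Omega$. The nonlinear Calder\'on-Zygmund theory initiated by T. Iwaniec \cite{Iwaniec} suggests that $\|j\|_{L^q}\lesssim\|\xi_1\|_{L^q}+\|\xi_2\|_{L^q}$ for $q>p$. However, empirical measures are singular, and \eqref{linear} describes the transport only on balls that are much larger than the displacement.

The same obstacle occurs in stochastic homogenization, where a solution is close to a homogenized one only above a random scale. L. Wang and Q. Xu \cite{WX} overcame it on Lipschitz domains, building on \cite{AD,GNO,Shen}. They introduce a Lipschitz continuous minimal radius, prove a qualitative approximation above that radius without boundary correctors, and insert it into the real-variable argument of Z. Shen. We follow their scheme. The role of the homogenized equation is played by the $p'$-Laplace equation, and the radius is defined as follows.

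\begin{definition}[minimal and admissible radii]\label{def:radius}
The \emph{minimal radius} of a nonempty compact set $\Gamma\subset\Ob\times\Ob$ is
\[
\chi_\Gamma(w):=\max_{(x,y)\in\Gamma}\Big(|x-y|-\tfrac14|x-w|\Big)_+,\qquad w\in\Ob .
\]
It is the least nonnegative $\frac14$-Lipschitz function with $|x-y|\le\chi_\Gamma(x)$ on $\Gamma$. For a coupling $\pi$ we put $\chi_\pi:=\chi_{\spt\pi}$. A $\frac14$-Lipschitz function $\chi\ge0$ on $\Ob$ is an \emph{admissible radius} for $\mu$ if some coupling of $\m$ and $\mu$ is concentrated on $\{(z,x):|x-z|\le\chi(z)\}$.
\end{definition}

An admissible radius measures the scale above which $\mu$ resembles $\m$. In contrast with homogenization, the scale at which the approximation starts also depends on the unknown displacement. We deal with this by truncating the maximal function at a radius determined by the solution itself (see Subsection \ref{sub:3.1}).

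\subsection{Main results and relation to previous works}

The range of exponents depends on the boundary. Let
\begin{equation}\label{pstar}
p_*:=\begin{cases}\infty,&\text{if $\Omega$ is convex or $C^1$};\\ p+\delta_0,&\text{if $\Omega$ is a general Lipschitz domain},\end{cases}
\end{equation}
where $\delta_0>0$ depends only on $d,p,M_0$ and comes from Lemma \ref{lem:RH}. If $p=2$, the second value may be replaced by $3+\delta_0$ for $d\ge3$ and by $4+\delta_0$ for $d=2$.

\begin{theorem}[Calder\'on-Zygmund estimates]\label{thm:1}
Let $1<p<q<p_*$. Let $\mu,\nu$ be probability measures on $\Ob$ and let $\pi$ be a $p$-optimal coupling of $\mu$ and $\nu$. Then
\begin{equation}\label{A}
\Big(\int|x-y|^q\,d\pi\Big)^{1/q}\lesssim_{\Omega,\rho,p,q}W_q(\mu,\m)+W_q(\nu,\m).
\end{equation}
If $\chi$ is an admissible radius for both $\mu$ and $\nu$, then
\begin{equation}\label{B}
\int_\Omega\chi_\pi^q\lesssim_{\Omega,\rho,p,q}\int_\Omega\chi^q .
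\end{equation}
Suppose in addition that $\Omega$ is convex or $C^1$. Then for every Muckenhoupt weight $\omega\in A_{q/p}$,
\begin{equation}\label{C}
\int_\Omega\chi_\pi^q\,\omega\lesssim_{\Omega,\rho,p,q,[\omega]_{A_{q/p}}}\int_\Omega\chi^q\,\omega .
\end{equation}
If moreover $\mu,\nu,\pi,\chi$ are random and $p<s<\infty$, then the annealed estimate
\begin{equation}\label{D}
\int_\Omega\langle\chi_\pi^s\rangle^{q/s}\,\omega\lesssim_{\Omega,\rho,p,q,s,[\omega]_{A_{q/p}}}\int_\Omega\langle\chi^s\rangle^{q/s}\,\omega
\end{equation}
holds as well.
\end{theorem}

\begin{remark}
Taking $\mu=\m$ in \eqref{A}, we see that the $p$-optimal map from $\m$ to any measure is also $q$-optimal up to a constant factor. For $p=2$ this is a nonlinear version of the $L^q$-boundedness of the Helmholtz projection. Indeed, let a map $T:\Omega\to\Ob$ have a polar factorization $T=\nabla\psi\circ S$ with $\psi$ convex and $S$ preserving $\m$, in the sense of Y. Brenier \cite{Brenier}. Then \eqref{A} and the triangle inequality give
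\[
\|\nabla\psi-\mathrm{id}\|_{L^q(\m)}+\|S-\mathrm{id}\|_{L^q(\m)}\lesssim\|T-\mathrm{id}\|_{L^q(\m)}\qquad\text{for }2<q<p_*.
\]
\end{remark}

\begin{remark}\label{rem:sharp}
Conversely, for $p=2$ and constant $\rho$, the estimate \eqref{A} implies that the Helmholtz projection is bounded on $L^q(\Omega)$ (Lemma \ref{lem:nec}). That projection is unbounded on some Lipschitz domains when $d=2$, $q>4$ and when $d=3$, $q>3$; see \cite{FMM}. The ranges stated after \eqref{pstar} are therefore sharp in these dimensions.

The estimate \eqref{A} fails for $p=1$. On the unit cube with $\rho=1$, let $\mu=\m$ and let $\nu$ be its image under $x_1\mapsto\min\{x_1+t,1\}$. Then $W_q(\nu,\m)\le t$. The coupling that sends $\{x_1<t\}$ straight to the face $\{x_1=1\}$ and fixes the rest is $1$-optimal, and its displacement has $L^q$ norm of order $t^{1/q}$.
\end{remark}

A general higher integrability bound for optimal maps is the estimate $\|T-\mathrm{id}\|_{L^\infty}^{p+d}\lesssim W_p^p$ of G. Bouchitt\'e, C. Jimenez and M. Rajesh \cite{BJR}. It is not linear in the data, and in the matching problem it loses a power of $n$. For $p=2$, M. Goldman and F. Otto \cite{GO} introduced the harmonic approximation of optimal maps. Together with M. Huesmann \cite{GHO} they extended it to rough measures, and described the displacement down to a microscopic scale. L. Koch \cite{Koch} obtained such an approximation for $p$-convex costs, and \cite{GKT} develops a large-scale regularity theory from an approximation of $p$-Laplace type. Our Lemma \ref{lem:approx} is a qualitative statement of the same kind. We prove it by compactness, using the dual potentials and no competitor, and it holds up to a Lipschitz boundary. To our knowledge \eqref{A} is new even for $p=2$.

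\medskip
We now return to the matching problem. Let $X_i,Y_i$ be independent with law $\m$, and set
\[
\mu_n:=\frac1n\sum_{i=1}^n\delta_{X_i},\qquad \nu_n:=\frac1n\sum_{i=1}^n\delta_{Y_i},\qquad \mathcal C_{n,p}:=W_p^p(\mu_n,\nu_n).
\]
We also set
\[
\mathcal D_{n,p,q}:=\max_\sigma\frac1n\sum_{i=1}^n|X_i-Y_{\sigma(i)}|^q,
\]
where the maximum is taken over the permutations that are optimal for the exponent $p$.

\begin{theorem}[random matching]\label{thm:2}
Let $d,n\ge2$, $1<p<\infty$ and $0<q<p_*$, and let $r_n$ be given by \eqref{rn}. Then
\begin{equation}\label{E}
\langle\mathcal D_{n,p,q}\rangle\lesssim_{\Omega,\rho,p,q}r_n^q .
\end{equation}
Suppose in addition that $\Omega$ is convex or $C^1$, so that every $q<\infty$ is allowed. Then for all $1\le s<\infty$,
\begin{equation}\label{F}
\big\langle|\mathcal C_{n,p}-\langle\mathcal C_{n,p}\rangle|^s\big\rangle^{1/s}\lesssim_{\Omega,\rho,p,s}n^{-1/2}r_n^{p-1}.
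\end{equation}
If moreover $d\ge3$, there is $C=C(\Omega,\rho,p,q)$ such that for every $\beta<\infty$,
\begin{equation}\label{G}
\mathbb P\big(\mathcal D_{n,p,q}>Cn^{-q/d}\big)\lesssim_{\Omega,\rho,p,q,\beta}n^{-\beta}.
\end{equation}
\end{theorem}

The cube is convex, so \eqref{E} proves \eqref{conj} for all $p>1$. In comparison with \cite{GKT}, the logarithmic factors are removed, and boundaries, nonconstant densities and $d=2$ are allowed. Concentration of the cost for $d\ge3$ was obtained in \cite{DMT} for $p<d^2/2$ and in \cite{GKT} for $p\ge2$. The idea of deducing it from bounds on the edges through a Poincar\'e inequality is taken from \cite{DMT}. For uniform points in the cube and $d\ge3$, the limit of $n^{p/d}\langle\mathcal C_{n,p}\rangle$ exists by \cite{GT}. Hence \eqref{F} and the Borel-Cantelli lemma show that $n^{p/d}\mathcal C_{n,p}$ converges almost surely for every $p>1$.

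Our results have two limitations. They say nothing about \eqref{conj} for $p=1$. Also, the constants come from a compactness argument, so we do not control their growth in $q$.

\subsection{Organization of the paper}

Section \ref{sec:2} contains the properties of the minimal radius and the approximation lemma. Theorem \ref{thm:1} is proved in Section \ref{sec:3} and Theorem \ref{thm:2} in Section \ref{sec:4}. Section \ref{sec:5} is an appendix. It states the known results that we use on weights and on the $p'$-Laplace equation, and justifies the first part of Remark \ref{rem:sharp}.

\subsection{Notations}

\begin{enumerate}
\item Estimates. We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Constants may depend on $\Omega$, $\rho$ and the exponents, and subscripts list the dependence when this is useful. They never depend on $\mu,\nu,\chi$ or $n$.
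\item Geometry. $R_0$ is the diameter of $\Omega$, and $D_r(w):=B_r(w)\cap\Omega$ for $w\in\Ob$. We omit the center when it is the origin.
\item Functions. $I_S$ is the indicator function of $S$, $\fint_S$ is the Lebesgue average, and
\[
Mh(w):=\sup_{r>0}\fint_{D_r(w)}|h|,\qquad w\in\Ob .
\]
We put $c(v):=|v|^p/p$. Its convex conjugate is $c^*(\xi)=|\xi|^{p'}/p'$.
\end{enumerate}

\section{Preliminaries}\label{sec:2}

We use two standard properties of a bounded Lipschitz domain. First,
\begin{equation}\label{vol}
|D_r(w)|\sim\min\{r,R_0\}^d\qquad\text{for all }w\in\Ob,\ r>0 .
\end{equation}
In particular $Mh$ is bounded by a constant times the Hardy-Littlewood maximal function of $hI_\Omega$. Second, there is $K\ge1$ such that any $x,y\in\Ob$ are joined in $\Ob$ by a curve of length at most $K|x-y|$.

A set $\Gamma$ is \emph{$s$-cyclically monotone} if, for any finitely many pairs $(x_i,y_i)\in\Gamma$, no permutation of the $y_i$ decreases $\sum_i|x_i-y_i|^s$. The support of an $s$-optimal coupling has this property \cite[Chapter 1]{San}. The first lemma says that a long edge forces all edges starting in some nearby ball to be long. It is a variant of the mechanism behind the estimate of \cite{BJR}.

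\begin{lemma}[long edges]\label{lem:chain}
Let $s>1$ and let $\Gamma\subset\Ob\times\Ob$ be $s$-cyclically monotone. There is $\kappa=\kappa(s,K)\in(0,1)$ with the following property. If $(x,y)\in\Gamma$ and $\ell:=|x-y|>0$, then there is $\bar w\in\Ob$ with $|\bar w-x|\le K\ell$ such that
\[
(x',y')\in\Gamma,\quad|x'-\bar w|\le2\kappa\ell\quad\Longrightarrow\quad|x'-y'|\ge\kappa\ell .
\]
\end{lemma}

\begin{proof}
Fix an integer $N$ with $N^{s-1}>(K+5)^s$ and let $\kappa:=1/N$. On a curve in $\Ob$ from $x$ to $y$ of length at most $K\ell$, choose points $w_0=x,w_1,\dots,w_N=y$ with $|w_i-w_{i-1}|\le K\kappa\ell$.

Suppose that none of $w_1,\dots,w_{N-1}$ has the required property. Then for $1\le i\le N-1$ there is $(x_i,y_i)\in\Gamma$ with $|x_i-w_i|\le2\kappa\ell$ and $|y_i-x_i|<\kappa\ell$. Put $x_0:=x$ and $y_N:=y$, and reassign $x_{i-1}$ to $y_i$ for $1\le i\le N$. Cyclical monotonicity gives
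\[
\ell^s\le\sum_{i=1}^N|y_i-x_{i-1}|^s\le N\big((K+5)\ell/N\big)^s<\ell^s,
\]
which is absurd.
\end{proof}

\begin{lemma}[size of the minimal radius]\label{lem:size}
Let $s>1$, let $\Gamma\subset\Ob\times\Ob$ be compact and $s$-cyclically monotone, and let $\chi\ge0$ be continuous on $\Ob$. Let $\gamma$ be a probability measure on triples $(z,x,y)$ such that $z$ has law $\m$, and such that $|x-z|\le\chi(z)$ and $(x,y)\in\Gamma$ almost everywhere. Write $\gamma_z$ for the conditional law given $z$, and put $E_1(z):=\int|x-y|\,d\gamma_z$.

There is $c_1=c_1(s,\Omega)>0$ such that, whenever $\chi_\Gamma(w)>0$, we can find
\begin{equation}\label{size}
R\ge\chi_\Gamma(w)\quad\text{with}\quad\fint_{D_R(w)}(E_1+\chi)\ge c_1R .
\end{equation}
In particular, $\chi_\Gamma\le c_1^{-1}M(E_1+\chi)$ on $\Ob$.
\end{lemma}

\begin{proof}
Let $(x,y)$ attain the maximum defining $\chi_\Gamma(w)$ and put $\ell:=|x-y|$. Then $\chi_\Gamma(w)\le\ell\le R_0$ and $|x-w|\le4\ell$. Take $\bar w$ from Lemma \ref{lem:chain}.

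For almost every $z\in D_{\kappa\ell}(\bar w)$ with $\chi(z)<\kappa\ell$, the measure $\gamma_z$ is concentrated on pairs $(x',y')\in\Gamma$ with $|x'-\bar w|\le2\kappa\ell$. Hence $E_1(z)\ge\kappa\ell$ for such $z$. It follows that $E_1+\chi\ge\kappa\ell$ almost everywhere on $D_{\kappa\ell}(\bar w)$. This set is contained in $D_R(w)$ for $R:=(K+5)\ell$, and \eqref{size} follows from \eqref{vol}.
\end{proof}

\begin{corollary}\label{cor:adm}
Let $1<q<\infty$. Every probability measure $\mu$ on $\Ob$ has an admissible radius $\chi$ with $\|\chi\|_{L^q(\Omega)}\lesssim W_q(\mu,\m)$.
\end{corollary}

\begin{proof}
Let $\pi_0$ be a $q$-optimal coupling of $\m$ and $\mu$. Then $\chi_{\pi_0}$ is admissible for $\mu$. Apply Lemma \ref{lem:size} with $s=q$, $\Gamma=\spt\pi_0$, $(x,y)$ of law $\pi_0$, $z=x$, and the zero function in place of $\chi$. The maximal theorem and Jensen's inequality give
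\[
\|\chi_{\pi_0}\|_{L^q}\lesssim\|ME_1\|_{L^q}\lesssim\|E_1\|_{L^q}\lesssim W_q(\mu,\m).\qedhere
\]
\end{proof}

We now fix the objects used until the end of Section \ref{sec:3}. Let $\pi$ be a $p$-optimal coupling of $\mu$ and $\nu$, and let $\chi$ be an admissible radius for both measures. By Kantorovich duality \cite[Chapter 1]{San}, there are $f,g\in C(\Ob)$ with
\begin{equation}\label{dual}
f(x)=\max_{y\in\Ob}\big(g(y)-c(y-x)\big),\qquad g(y)=\min_{x\in\Ob}\big(f(x)+c(y-x)\big),
\end{equation}
such that $\spt\pi$ is contained in the contact set
\[
\Gamma:=\{(x,y)\in\Ob\times\Ob:\ g(y)-f(x)=c(y-x)\}.
\]
This set is compact and $p$-cyclically monotone, and both of its projections equal $\Ob$.

By gluing three couplings, we obtain a probability measure $\gamma$ on quadruples $(z,x,y,z')$ such that
\begin{equation}\label{glue}
\begin{gathered}
z\text{ and }z'\text{ have law }\m,\qquad(x,y)\text{ has law }\pi,\\
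|x-z|\le\chi(z)\quad\text{and}\quad|y-z'|\le\chi(z')\qquad\gamma\text{-a.e.}
\end{gathered}
\end{equation}
Finally we put
\[
E(z):=\Big(\int|x-y|^p\,d\gamma_z\Big)^{1/p},\qquad\chi_*:=\chi_\Gamma+\chi .
\]

\begin{lemma}[control by the minimal radius]\label{lem:control}
The function $\chi_*$ is $\frac12$-Lipschitz and satisfies $\chi_*\lesssim M(E+\chi)$. For $\gamma$-almost every quadruple,
\begin{equation}\label{comp}
\chi_*(z)\sim\chi_*(x)\sim\chi_*(y)\sim\chi_*(z'),\qquad|x-y|+|z-z'|\lesssim\chi_*(z).
\end{equation}
For all $a,b\in\Ob$,
\begin{equation}\label{lip}
|f(a)-f(b)|+|g(a)-g(b)|\lesssim\big(\chi_*(a)+|a-b|\big)^{p-1}|a-b| .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:size}, since $E_1\le E$ and $\chi\le M\chi$.

If $|a-b|\le\chi_*(a)$, then $\frac12\chi_*(a)\le\chi_*(b)\le\frac32\chi_*(a)$. Applying this to $(a,b)=(z,x)$, $(x,y)$ and $(z',y)$ gives \eqref{comp}.

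Given $a\in\Ob$, choose $y$ with $(a,y)\in\Gamma$. Then $|y-a|\le\chi_*(a)$, and by \eqref{dual},
\[
f(a)-f(b)\le c(y-b)-c(y-a)\le\big(\chi_*(a)+|a-b|\big)^{p-1}|a-b| .
\]
Exchanging $a$ and $b$ and using $\chi_*(b)\le\chi_*(a)+|a-b|$, we obtain \eqref{lip} for $f$. For $g$, choose $x$ with $(x,a)\in\Gamma$. Then $|x-a|\le\chi_*(x)\le2\chi_*(a)$ and $g(b)-g(a)\le c(b-x)-c(a-x)$, and we conclude in the same way.
\end{proof}

The next lemma is the main step. It concerns balls that are small compared with the domain and large compared with the displacement.

\begin{lemma}[qualitative approximation]\label{lem:approx}
Let $p<p_1<p_*$. There is $C_0=C_0(d,p,p_1,M_0)$ such that for every $\eta>0$ there exists $0<\theta<\min\{1,R_0\}$, depending only on $\eta,p,p_1,\Omega,\rho$, with the following property. Suppose that $w\in\Ob$, $0<r\le\theta$, $0<\lambda\le\theta r$, and
\begin{equation}\label{hyp}
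\fint_{D_R(w)}E^p\le\lambda^p,\qquad\fint_{D_R(w)}\chi^p\le(\theta\lambda)^p\qquad\text{for all }R\ge r .
\end{equation}
Then there is a function $V\ge0$ on $D_{6r}(w)$ such that
\begin{equation}\label{concl}
\int_{D_{6r}(w)}|E-V|^p\le\eta\lambda^pr^d,\qquad\int_{D_{6r}(w)}V^{p_1}\le(C_0\lambda)^{p_1}r^d .
\end{equation}
\end{lemma}

\begin{proof}
Let $C_0:=C_1|B_{R_1}|^{1/p}$, with $C_1$ and $R_1$ from Lemma \ref{lem:RH}. Suppose that the claim fails for some $\eta>0$. Then there are $\theta_k\to0$ and corresponding measures, radii $\chi$ and parameters $w_k,r_k,\lambda_k$ for which the hypotheses hold with $\theta=\theta_k$ but no $V$ satisfies \eqref{concl}. We pass to subsequences without relabeling.

\step{1} \emph{Blow-up and a priori bounds.}
Apply the map $a\mapsto(a-w_k)/r_k$ to all points. Divide $E,\chi,\chi_*$ by $r_k$, divide $f,g$ by $r_k^p$, and divide $\gamma$ by $\rho(w_k)r_k^d$. We keep the same letters for the rescaled objects and mostly omit $k$. Lemma \ref{lem:control} is invariant under this rescaling.

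The new domain is $\Omega_k=(\Omega-w_k)/r_k$, and from now on $D_R=B_R\cap\Omega_k$. The $z$- and $z'$-marginals of $\gamma$ both have the density $\rho_k=\rho(w_k+r_k\,\cdot)/\rho(w_k)$ on $\Omega_k$. Since $r_k\to0$, we have $\sup_{D_R}|\rho_k-1|\to0$ for every $R$.

There are two possibilities along a subsequence. Either $\Omega_k$ exhausts $U:=\R^d$. Or, in fixed coordinates and in each fixed ball, $\Omega_k$ is eventually the region above the graph of an $M_0$-Lipschitz function $\varphi_k$, and $\varphi_k\to\varphi$ locally uniformly. In that case let $U$ be the region above the graph of $\varphi$. If $\Omega$ is convex, so is $U$. If $\Omega$ is $C^1$, then $U$ is $\R^d$ or a half-space, and is again convex.

Put $\eps:=\lambda_k/r_k\le\theta_k$. The hypothesis \eqref{hyp} becomes
\begin{equation}\label{hyp2}
\fint_{D_R}E^p\le\eps^p,\qquad\fint_{D_R}\chi^p\le(\theta_k\eps)^p\qquad\text{for all }R\ge1 .
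\end{equation}
We claim that for each fixed $R\ge1$,
\begin{equation}\label{apriori}
\int_{D_R}\chi_*^p\lesssim R^d\eps^p\qquad\text{and}\qquad\sup_{D_R}\chi_*\to0 .
\end{equation}
To see this, split $E+\chi$ into its parts inside and outside $B_{2R}$. By \eqref{hyp2} and \eqref{vol}, the maximal function of the outer part is $O(\eps)$ on $D_R$. The maximal theorem in $L^p$ applies to the inner part. Since $\chi_*\lesssim M(E+\chi)$, this gives the first bound. Next let $a\in D_R$ and $t:=\min\{\chi_*(a),1\}$. Then $\chi_*\ge t/2$ on $D_t(a)\subset D_{R+1}$, so $t^{p+d}\lesssim R^d\eps^p$. This gives the second bound.

Subtract the same constant from $f$ and $g$ so that $\int_{D_1}f=0$, and set
\[
u_k:=\eps^{1-p}f,\qquad E_k:=\eps^{-1}E\,I_{\Omega_k},\qquad j_k(z):=\eps^{-1}\rho_k(z)I_{\Omega_k}(z)\int(y-x)\,d\gamma_z .
\]
By \eqref{lip}, $|\nabla u_k|\lesssim(\chi_*/\eps)^{p-1}$, and this is bounded in $L^{p'}(D_R)$ by \eqref{apriori}. If there is a boundary, extend $u_k$ by vertical reflection across the graph of $\varphi_k$. By Poincar\'e's inequality, $u_k$ is then bounded in $W^{1,p'}(B_R)$ for every $R$. Moreover $|j_k|\le\rho_kE_k$, and $E_k$ is bounded in $L^p(B_R)$. We may therefore assume that
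\begin{gather*}
u_k\to u\ \text{ weakly in }W^{1,p'}_{\rm loc}(\R^d)\text{ and strongly in }L^{p'}_{\rm loc}(\R^d),\\
j_k\rightharpoonup j\ \text{ and }\ E_k\rightharpoonup E_\infty\ \text{ in }L^p_{\rm loc}(\R^d).
\end{gather*}
Then $|j|\le E_\infty$, and both functions vanish almost everywhere outside $U$.

In the next two steps, $\chi_*$ is evaluated at $z$ and $\tau:=\chi(z)+\chi(z')$. Let $\|\cdot\|_{t,R}$ be the $L^t$ norm for the restriction of $\gamma$ to $\{z\in D_R\}$. By \eqref{comp} and \eqref{apriori}, if one of $z,z'$ lies in $D_R$, then for large $k$ both lie in $D_{R+1}$. Hence \eqref{hyp2}, \eqref{apriori} and the bound on $u_k$ give
\begin{equation}\label{errors}
\|\tau+\chi_*^2\|_{p,R}=o(\eps),\qquad\big\||f(z)|+\chi_*^{p-1}\big\|_{p',R}=O(\eps^{p-1}).
\end{equation}

\step{2} \emph{The limit flux is divergence free.}
Let $\zeta\in C_c^\infty(\R^d)$. By \eqref{glue}, \eqref{comp} and Taylor's formula,
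\begin{equation}\label{taylor}
\zeta(z')-\zeta(z)=\nabla\zeta(z)\cdot(y-x)+O(\tau+\chi_*^2).
\end{equation}
For a fixed large $R$, the terms involving $\zeta$ vanish unless $z\in D_R$. The left-hand side has $\gamma$-integral zero, because $z$ and $z'$ have the same law. Dividing by $\eps$ and using \eqref{errors}, we obtain
\begin{equation}\label{div}
\int j\cdot\nabla\zeta=0\qquad\text{for all }\zeta\in C_c^\infty(\R^d).
\end{equation}
The test functions need not vanish on $\partial U$, so \eqref{div} includes the no-flux condition. By density it extends to compactly supported functions in $W^{1,p'}(\R^d)$.

\step{3} \emph{An energy identity.}
Let $0\le\zeta\in C_c^\infty(\R^d)$. Since $z$ and $z'$ have the same law,
\begin{equation}\label{identity}
\int\zeta(z)\big(g(z')-f(z)\big)d\gamma+\int_{\Omega_k}\zeta(f-g)\rho_k=-\int\big(\zeta(z')-\zeta(z)\big)g(z')\,d\gamma .
\end{equation}
We have $g(y)-f(x)=c(y-x)$ almost everywhere. So \eqref{lip} and \eqref{comp} give
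\[
g(z')-f(z)=c(y-x)+O(\chi_*^{p-1}\tau),\qquad\text{and in particular}\qquad g(z')=f(z)+O(\chi_*^p).
\]
Combining the last relation with \eqref{taylor} and with $\zeta(z')-\zeta(z)=O(\chi_*)$, we find
\[
\big(\zeta(z')-\zeta(z)\big)g(z')=f(z)\nabla\zeta(z)\cdot(y-x)+O\Big(\big(|f(z)|+\chi_*^{p-1}\big)(\tau+\chi_*^2)\Big).
\]
Insert these expansions into \eqref{identity}. By H\"older's inequality and \eqref{errors}, the error terms contribute $o(\eps^p)$. After division by $\eps^p$, the right-hand side is $-\int u_k\nabla\zeta\cdot j_k+o(1)$. This converges to $-\int u\nabla\zeta\cdot j$, which equals $\int\zeta\nabla u\cdot j$ by \eqref{div} applied to $\zeta u$. Therefore
\begin{equation}\label{energy}
\lim_{k\to\infty}\Big\{\frac1p\int_{\Omega_k}\zeta E_k^p\rho_k+\eps^{-p}\int_{\Omega_k}\zeta(f-g)\rho_k\Big\}=\int_U\zeta\,\nabla u\cdot j .
\end{equation}

\step{4} \emph{A lower bound for $f-g$.}
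Let $b\in C_c^\infty(U;\R^d)$. For large $k$, the points $z-t\eps b(z)$ with $0\le t\le1$ lie in $\Omega_k$ whenever $z$ does. By \eqref{dual}, $g(z)\le f(z-\eps b(z))+c(\eps b(z))$. Hence, on $\Omega_k$,
\[
\eps^{-p}(f-g)(z)\ge\frac{u_k(z)-u_k(z-\eps b(z))}{\eps}-c(b(z)).
\]
The maps $z\mapsto z-t\eps b(z)$ are diffeomorphisms that tend to the identity in $C^1$, uniformly in $t$. Write the difference quotient as $\int_0^1\nabla u_k(z-t\eps b(z))\cdot b(z)\,dt$ and change variables. Its integral against $\zeta\rho_k$ then takes the form $\int\nabla u_k\cdot b_k$, where the $b_k$ are supported in a fixed compact set and converge uniformly to $\zeta b$. It follows that
\[
\liminf_{k\to\infty}\eps^{-p}\int_{\Omega_k}\zeta(f-g)\rho_k\ge\int_U\zeta\big(\nabla u\cdot b-c(b)\big).
\]
Letting $b$ approach $|\nabla u|^{p'-2}\nabla u$ in $L^p(U\cap\spt\zeta)$, we arrive at
\begin{equation}\label{lsc}
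\liminf_{k\to\infty}\eps^{-p}\int_{\Omega_k}\zeta(f-g)\rho_k\ge\int_U\zeta\,c^*(\nabla u).
\end{equation}

\step{5} \emph{Conclusion.}
We use in turn $|j|\le E_\infty$, weak lower semicontinuity, \eqref{energy} with \eqref{lsc}, and Young's inequality:
\begin{align*}
\int\zeta\,c(j)\le\frac1p\int\zeta E_\infty^p&\le\liminf_{k\to\infty}\frac1p\int\zeta E_k^p\le\limsup_{k\to\infty}\frac1p\int\zeta E_k^p\\
&\le\int_U\zeta\big(\nabla u\cdot j-c^*(\nabla u)\big)\le\int\zeta\,c(j).
\end{align*}
All these inequalities are thus equalities, for every $\zeta\ge0$. Equality in Young's inequality gives $j=|\nabla u|^{p'-2}\nabla u\,I_U$. We also obtain $E_\infty=|j|$ and $\int\zeta E_k^p\to\int\zeta|j|^p$. By the uniform convexity of $L^p(\zeta\,dx)$, $E_k\to|j|$ strongly in $L^p_{\rm loc}(\R^d)$.

In view of \eqref{div}, Lemma \ref{lem:RH} applies to $j$. Together with \eqref{hyp2} it gives
\[
\|j\|_{L^{p_1}(B_6)}\le C_1\|j\|_{L^p(B_{R_1})}\le C_0 .
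\]
In the original variables, $V:=\lambda_k|j|((\cdot-w_k)/r_k)$ therefore satisfies \eqref{concl} for large $k$. This is a contradiction.
\end{proof}

\section{Calder\'on-Zygmund estimates}\label{sec:3}

\subsection{Outline of the basic ingredients}\label{sub:3.1}

We use the level set method of L. Caffarelli and I. Peral \cite{CP}, in the form developed by Shen \cite{Shen}. On each stopping ball, $E$ is split into a small part $E-V$ and a part $V$ with higher integrability.

Lemma \ref{lem:approx} provides this splitting at height $\lambda$ only on balls of radius at least $\lambda/\theta$. In \cite{WX}, small balls are handled by averaging the gradient at the minimal radius. Here the threshold depends on $\lambda$, so we build it into the maximal function and define
\begin{equation}\label{FG}
F(w):=\sup_{r>0}\,\min\Big\{\theta r,\Big(\fint_{D_r(w)}E^p\Big)^{1/p}\Big\},\qquad G:=\big(M(\chi^p)\big)^{1/p}.
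\end{equation}
The function $F$ is lower semicontinuous and bounded by $R_0$. The proof has two parts.

\medskip\noindent\textbf{Step A.} Every stopping ball for $F$ at height $\lambda$ has radius larger than $\lambda/\theta$. Lemma \ref{lem:approx} then yields a level set inequality whose main constant does not depend on $\theta$. Hence $F$ is controlled by $G$ in $L^q$.

\medskip\noindent\textbf{Step B.} Once $\theta$ is fixed, Lemma \ref{lem:size} recovers the small scales, because it implies $\chi_\Gamma\lesssim_\theta F+G$.

\subsection{Quenched estimates}

We treat two cases together. Either $\omega=1$ and $p<q<p_*$, or $p_*=\infty$, $p<q<\infty$ and $\omega\in A_{q/p}$. Let $\alpha\in(0,1]$ be the exponent in \eqref{Ainf}, with $\alpha=1$ in the first case. In both cases we can fix $p_1$ with
\begin{equation}\label{p1}
q/\alpha<p_1<p_* .
\end{equation}

\begin{lemma}[level set inequality]\label{lem:level}
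There are constants $C_2,A_0\ge1$ and $c_2\in(0,1)$, independent of $\eta$, with the following property. Let $\eta\in(0,1)$, let $\theta$ be given by Lemma \ref{lem:approx}, and define $F,G$ by \eqref{FG}. Then there are $\delta\sim\theta$ and $\lambda_0\lesssim\theta^{-d/p}\|E\|_{L^p(\Omega)}$ such that
\begin{equation}\label{level}
\omega\big(\{F>A\lambda,\ G\le\delta\lambda\}\big)\le C_2\big(\eta A^{-p}+A^{-p_1}\big)^\alpha\,\omega\big(\{F>c_2\lambda\}\big)
\end{equation}
for all $A\ge A_0$ and $\lambda>\lambda_0$.
\end{lemma}

\begin{proof}
The implicit constants in this proof do not depend on $\eta,\theta,A,\lambda$.

\step{1} \emph{Stopping balls.}
By \eqref{vol}, we can choose $\lambda_0$ as in the statement so that $\fint_{D_r(w)}E^p\le\lambda_0^p$ for all $w\in\Ob$ and $r\ge\theta$. Let $\lambda>\lambda_0$ and $F(w)>\lambda$. Then $\fint_{D_r(w)}E^p>\lambda^p$ for some $r>\lambda/\theta$. Let $r(w)$ be the supremum of such radii. The average is continuous in $r$, so
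\begin{equation}\label{stop}
\frac\lambda\theta<r(w)\le\theta,\qquad\fint_{D_{r(w)}(w)}E^p=\lambda^p,\qquad\fint_{D_R(w)}E^p\le\lambda^p\quad\text{for }R\ge r(w).
\end{equation}
By Vitali's lemma there are countably many disjoint balls $B_{r_i}(w_i)$, with $r_i=r(w_i)$, such that the balls $B_{5r_i}(w_i)$ cover $\{F>\lambda\}$.

If $w\in D_{r_i}(w_i)$, then $D_{2r_i}(w)\supset D_{r_i}(w_i)$ and $2\theta r_i>\lambda$. So \eqref{stop} and \eqref{vol} give $F(w)\gtrsim\lambda$. Thus there is $c_2$ such that
\begin{equation}\label{inside}
D_{r_i}(w_i)\subset\{F>c_2\lambda\}\qquad\text{for all }i .
\end{equation}

\step{2} \emph{The estimate in one ball.}
Let $S_i:=B_{5r_i}(w_i)\cap\{F>A\lambda,\ G\le\delta\lambda\}$, and suppose that $S_i$ is not empty. For $w\in S_i$ and $R\ge r_i$ we have $D_R(w_i)\subset D_{6R}(w)$. Hence $\fint_{D_R(w_i)}\chi^p\lesssim(\delta\lambda)^p$. We take $\delta$ to be a small fixed multiple of $\theta$, so that this average is at most $(\theta\lambda)^p$. In view of \eqref{stop}, Lemma \ref{lem:approx} applies at $(w_i,r_i)$ and gives a function $V$ on $D^i:=D_{6r_i}(w_i)$.

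For $w\in S_i$ and $r\ge r_i$ we also have $D_r(w)\subset D_{6r}(w_i)$, so $\fint_{D_r(w)}E^p\lesssim\lambda^p$. If $A_0$ is large, the inequality $F(w)>A\lambda$ must therefore come from a radius $r<r_i$. For such a radius $D_r(w)\subset D^i$. Consequently, on $S_i$,
\[
(A\lambda)^p<M(E^pI_{D^i})\le2^pM\big(|E-V|^pI_{D^i}\big)+2^pM\big(V^pI_{D^i}\big).
\]
We apply the weak $(1,1)$ bound to the first term and the $L^{p_1/p}$ bound to the second. By \eqref{concl},
\[
|S_i|\lesssim\big(\eta A^{-p}+A^{-p_1}\big)r_i^d .
\]

\step{3} \emph{Summation.}
By \eqref{Ainf} and \eqref{vol},
\[
\omega(S_i)\lesssim\big(\eta A^{-p}+A^{-p_1}\big)^\alpha\omega\big(B_{5r_i}(w_i)\big)\lesssim\big(\eta A^{-p}+A^{-p_1}\big)^\alpha\omega\big(D_{r_i}(w_i)\big).
\]
The sets $D_{r_i}(w_i)$ are disjoint, so \eqref{level} follows from \eqref{inside}.
\end{proof}

\begin{proposition}\label{prop:quenched}
In both of the cases above, $\int_\Omega\chi_*^q\,\omega\lesssim\int_\Omega\chi^q\,\omega$. The constant depends on $\omega$ only through an upper bound for $[\omega]_{A_{q/p}}$.
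\end{proposition}

\begin{proof}
By \eqref{p1}, we can first choose $A\ge A_0$ large and then $\eta$ small so that
\[
C_2(A/c_2)^q\big(\eta A^{-p}+A^{-p_1}\big)^\alpha\le\tfrac12 .
\]
This fixes $\theta$ and $\delta$. Multiply \eqref{level} by $qA^q\lambda^{q-1}$ and integrate over $\lambda>\lambda_0$. We obtain
\[
\int_\Omega F^q\omega\le(A\lambda_0)^q\omega(\Omega)+\frac12\int_\Omega F^q\omega+(A/\delta)^q\int_\Omega G^q\omega .
\]
Since $F$ is bounded, the middle term can be absorbed. Since $\pi$ is $p$-optimal and $\chi$ is admissible,
\[
\lambda_0\lesssim\|E\|_{L^p(\Omega)}\lesssim W_p(\mu,\nu)\le W_p(\mu,\m)+W_p(\nu,\m)\lesssim\|\chi\|_{L^p(\Omega)}\lesssim\inf_\Omega G .
\]
The maximal theorem in $L^{q/p}(\omega)$ now gives
\begin{equation}\label{Fbound}
\int_\Omega F^q\omega\lesssim\int_\Omega G^q\omega\lesssim\int_\Omega\chi^q\omega .
\end{equation}

It remains to carry out Step B. Let $\chi_\Gamma(w)>0$ and take $R\ge\chi_\Gamma(w)$ from \eqref{size}. At least one of $\chi$ and $E$ has average at least $c_1R/2$ on $D_R(w)$. In the first case $G(w)\ge c_1R/2$. In the second case $F(w)\ge\min\{\theta,c_1/2\}R$. Hence $\chi_\Gamma\lesssim F+G$, and the proposition follows from \eqref{Fbound}.
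\end{proof}

\subsection{Annealed estimates}

\begin{proposition}\label{prop:annealed}
If $\Omega$ is convex or $C^1$, then \eqref{D} holds.
\end{proposition}

\begin{proof}
Put $h_1:=\langle\chi_\pi^s\rangle^{p/s}I_\Omega$ and $h_2:=\langle\chi^s\rangle^{p/s}I_\Omega$. Apply Proposition \ref{prop:quenched} with the exponent $s$ to each realization. Its constant is deterministic and $\chi_\pi\le\chi_*$. Taking expectations, we find
\[
\int h_1^{s/p}\omega\lesssim_{[\omega]_{A_{s/p}}}\int h_2^{s/p}\omega\qquad\text{for every }\omega\in A_{s/p}.
\]
By extrapolation (Lemma \ref{lem:weights}), the same inequality holds with $q/p$ in place of $s/p$. This is \eqref{D}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:1}.}
Since $\chi_\pi\le\chi_*$, Propositions \ref{prop:quenched} and \ref{prop:annealed} give \eqref{B}, \eqref{C} and \eqref{D}. To prove \eqref{A}, let $\chi$ be the maximum of the radii that Corollary \ref{cor:adm} provides for $\mu$ and $\nu$. It is admissible for both measures. By \eqref{comp} and Proposition \ref{prop:quenched},
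\[
\int|x-y|^qd\pi\lesssim\int\chi_*^q\,d\m\lesssim\int_\Omega\chi^q\lesssim W_q^q(\mu,\m)+W_q^q(\nu,\m).\tag*{\qed}
\]

\section{Random matching}\label{sec:4}

\subsection{Moment estimates}

The following bound is well known, at least on the cube (see \cite{AKT,Ledoux}). We include a short proof in our setting.

\begin{lemma}\label{lem:emp}
For $1<q<\infty$ we have $\langle W_q^q(\mu_n,\m)\rangle\lesssim r_n^q$.
\end{lemma}

\begin{proof}
We use two known facts about a bounded Lipschitz domain. First, by \cite{ADM} there is a kernel $\mathcal K$ on $\Omega\times\Omega$ with $|\mathcal K(x,y)|\lesssim|x-y|^{1-d}$ such that, for $\psi\in C^\infty(\Ob)$,
\[
\psi(y)-\int_\Omega\mathcal K(x,y)\cdot\nabla\psi(x)\,dx\quad\text{does not depend on }y .
\]
Second, by \cite[Lemma 2.2]{AGT}, every absolutely continuous probability measure $\tilde\mu$ on $\Omega$ satisfies
\begin{equation}\label{peyre}
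W_q(\tilde\mu,\m)\lesssim\sup\Big\{\int\psi\,d(\tilde\mu-\m):\ \|\nabla\psi\|_{L^{q'}(\Omega)}\le1\Big\}.
\end{equation}

Let $h:=n^{-1/d}$. Partition $\Omega$ into the Voronoi cells $P_i$ of a maximal $h$-separated subset. Each cell has diameter at most $2h$, and $|P_i|\gtrsim h^d$. Put
\[
\tilde\mu:=\sum_i\frac{\mu_n(P_i)}{\m(P_i)}\,I_{P_i}\,\m ,
\]
so that $W_q(\mu_n,\tilde\mu)\le2h$. Let $\tilde{\mathcal K}(x,y)$ be the $\m$-average of $\mathcal K(x,\cdot)$ over the cell containing $y$. Then $|\tilde{\mathcal K}(x,y)|\lesssim(|x-y|+h)^{1-d}$. The field
\[
J(x):=\int\tilde{\mathcal K}(x,y)\,d(\mu_n-\m)(y)
\]
satisfies $\int\psi\,d(\tilde\mu-\m)=\int_\Omega J\cdot\nabla\psi$. So \eqref{peyre} gives $W_q(\tilde\mu,\m)\lesssim\|J\|_{L^q(\Omega)}$.

For fixed $x$, $J(x)$ is an average of $n$ independent centered vectors. By Bernstein's inequality,
\[
\langle|J(x)|^q\rangle^{1/q}\lesssim n^{-1/2}\|\tilde{\mathcal K}(x,\cdot)\|_{L^2(\Omega)}+n^{-1}\|\tilde{\mathcal K}(x,\cdot)\|_{L^\infty(\Omega)}\lesssim r_n .
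\]
Here we used that the $L^2$ norm is $O(h^{1-d/2})$ for $d\ge3$ and $O(\ln^{1/2}n)$ for $d=2$. Integrating in $x$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:moments}
The estimate \eqref{E} holds.
\end{proposition}

\begin{proof}
By H\"older's inequality we may assume $p<q<p_*$. If $\sigma$ is an optimal permutation, then $\frac1n\sum_i\delta_{(X_i,Y_{\sigma(i)})}$ is a $p$-optimal coupling by Birkhoff's theorem. Hence \eqref{A} gives, for every realization,
\begin{equation}\label{pathwise}
\mathcal D_{n,p,q}\lesssim W_q^q(\mu_n,\m)+W_q^q(\nu_n,\m).
\end{equation}
We take expectations and apply Lemma \ref{lem:emp}.
\end{proof}

\subsection{Fluctuation estimates}

\begin{proposition}\label{prop:fluct}
If $\Omega$ is convex or $C^1$, then \eqref{F} holds. If in addition $d\ge3$, then \eqref{G} holds.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Proof of \eqref{F}.}
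The measure $\m$ satisfies a Poincar\'e inequality. By tensorization, so does $\m^{\otimes2n}$, with the same constant. Let $Z$ be a centered Lipschitz function on $\Omega^{2n}$, and write $\|\cdot\|_s$ for the norm of $L^s(\m^{\otimes2n})$. For $s\ge4$, the Poincar\'e inequality for $|Z|^{s/2}$ gives
\[
\|Z\|_s^s\le\|Z\|_{s/2}^s+Cs^2\|Z\|_s^{s-2}\|\nabla Z\|_s^2 .
\]
By induction, $\|Z\|_s\lesssim_s\|\nabla Z\|_s$ for $s=2,4,8,\dots$. It suffices to prove \eqref{F} for these $s$.

The cost $\mathcal C_{n,p}$ is a minimum of finitely many $C^1$ functions of the points. Where it is differentiable, its gradient is that of any function attaining the minimum. Thus, almost everywhere,
\[
|\nabla\mathcal C_{n,p}|^2\le\frac{2p^2}n\,\mathcal D_{n,p,2p-2}.
\]
By Jensen's inequality and \eqref{E},
\[
\langle|\nabla\mathcal C_{n,p}|^s\rangle\lesssim n^{-s/2}\langle\mathcal D_{n,p,s(p-1)}\rangle\lesssim\big(n^{-1/2}r_n^{p-1}\big)^s .
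\]
This proves \eqref{F}.

\step{2} \emph{Proof of \eqref{G}.}
We may assume $q>p$. The function $W_q^q(\mu_n,\cdot)$ is convex and $\langle\nu_n\rangle=\m$. So $W_q^q(\mu_n,\m)$ is at most the conditional expectation of $\mathcal C_{n,q}$ given $X_1,\dots,X_n$. By Jensen's inequality and \eqref{F} for the exponent $q$,
\[
\big\langle\big(W_q^q(\mu_n,\m)-\langle\mathcal C_{n,q}\rangle\big)_+^s\big\rangle\lesssim_s\big(n^{-1/2}r_n^{q-1}\big)^s .
\]
Lemma \ref{lem:emp} gives $\langle\mathcal C_{n,q}\rangle\le C_3r_n^q$ for some constant $C_3$. By Markov's inequality,
\[
\mathbb P\big(W_q^q(\mu_n,\m)>(C_3+1)r_n^q\big)\lesssim_s n^{-s(\frac12-\frac1d)}.
\]
The same holds for $\nu_n$. Since $d\ge3$ and $s$ is arbitrary, \eqref{G} follows from \eqref{pathwise}.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:2}.}
Combine Propositions \ref{prop:moments} and \ref{prop:fluct}.\qed

\section{Appendix}\label{sec:5}

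Let $1<t<\infty$. A weight $\omega$ on $\R^d$ belongs to $A_t$ if
\[
[\omega]_{A_t}:=\sup_B\Big(\fint_B\omega\Big)\Big(\fint_B\omega^{-1/(t-1)}\Big)^{t-1}<\infty,
\]
where the supremum is over all balls. We write $\omega(S):=\int_S\omega$.

\begin{lemma}[weights, \cite{Duo,CMP}]\label{lem:weights}
Let $\omega\in A_t$. The Hardy-Littlewood maximal operator is bounded on $L^t(\omega)$. There is $\alpha\in(0,1]$ such that, for all balls $B$ and measurable sets $S\subset B$,
\begin{equation}\label{Ainf}
\Big(\frac{|S|}{|B|}\Big)^t\lesssim\frac{\omega(S)}{\omega(B)}\lesssim\Big(\frac{|S|}{|B|}\Big)^\alpha .
\end{equation}
The constants and $\alpha$ depend only on $d$, $t$ and an upper bound for $[\omega]_{A_t}$.

Moreover, let $h_1,h_2\ge0$ be bounded with compact support. Suppose that for one $t\in(1,\infty)$ we have $\int h_1^t\omega\le C([\omega]_{A_t})\int h_2^t\omega$ for all $\omega\in A_t$, with $C(\cdot)$ increasing. Then such an inequality holds for every $t\in(1,\infty)$.
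\end{lemma}

\begin{lemma}[reverse H\"older's inequality]\label{lem:RH}
Let $U$ be $\R^d$ or the region above the graph of an $M_0$-Lipschitz function on $\R^{d-1}$. Let $u\in W^{1,p'}_{\rm loc}(\R^d)$, and suppose that $j:=|\nabla u|^{p'-2}\nabla u\,I_U$ satisfies \eqref{div}. There is $\delta_0=\delta_0(d,p,M_0)>0$ such that
\[
\|j\|_{L^{p_1}(B_6)}\le C_1\|j\|_{L^p(B_{R_1})},
\]
with $C_1,R_1\ge1$ depending only on $d,p,p_1,M_0$, in each of the following cases:
\begin{enumerate}
\item[(a)] $U$ is convex and $p<p_1<\infty$;
\item[(b)] $p<p_1<p+\delta_0$;
\item[(c)] $p=2$, and $2<p_1<3+\delta_0$ if $d\ge3$, or $2<p_1<4+\delta_0$ if $d=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $u$ is $p'$-harmonic in $U$ with zero Neumann data, and $|j|^p=|\nabla u|^{p'}$ in $U$.

(a) The interior gradient bound for $p'$-harmonic functions is classical \cite{DiB}. A. Banerjee and J. Lewis \cite{BL} proved its boundary version for zero Neumann data in convex domains. For $\hat x\in\partial U$ and $r>0$, it reads
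\[
\sup_{U\cap B_r(\hat x)}|\nabla u|^{p'}\le Cr^{-d}\int_{U\cap B_{4r}(\hat x)}|\nabla u|^{p'},
\]
where $C$ depends only on $d$, $p$ and $r^d/|U\cap B_r(\hat x)|$. We use it with $r=18$ if $\partial U$ meets $B_{12}$, and the interior bound otherwise. When $\Omega$ is a cube, the boundary bound also follows from the interior one by even reflection.

(b) Testing \eqref{div} with $\zeta^{p'}(u-a)$, where $\zeta$ is a cut-off function and $a$ is a constant, gives Caccioppoli's inequality on every ball, including balls that meet $\partial U$. The Sobolev-Poincar\'e inequality and Gehring's lemma (see \cite[Chapter 6]{GM}) then give the higher integrability of $|\nabla u|I_U$.

(c) This is the weak reverse H\"older inequality for harmonic functions with zero Neumann data on a Lipschitz boundary; see J. Geng \cite{Geng}.
\end{proof}

\begin{lemma}[necessity]\label{lem:nec}
Let $\rho$ be constant, $p=2$ and $2<q<\infty$, and suppose that \eqref{A} holds. Given $\xi\in C_c^\infty(\Omega;\R^d)$, let $\phi\in H^1(\Omega)$ solve $\int_\Omega(\nabla\phi-\xi)\cdot\nabla\psi=0$ for all $\psi\in H^1(\Omega)$. Then $\|\nabla\phi\|_{L^q(\Omega)}\lesssim\|\xi\|_{L^q(\Omega)}$.
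\end{lemma}

\begin{proof}
For small $t>0$, let $\nu_t$ be the image of $\m$ under $z\mapsto z+t\xi(z)$. Then $W_q(\nu_t,\m)\lesssim t\|\xi\|_{L^q}$. By \cite{Brenier}, the $2$-optimal map from $\m$ to $\nu_t$ has the form $z+t\nabla\phi_t(z)$. So \eqref{A} gives $\|\nabla\phi_t\|_{L^q}\lesssim\|\xi\|_{L^q}$.

For $\psi\in C_c^\infty(\R^d)$ we have $\int_\Omega\psi(z+t\nabla\phi_t)=\int_\Omega\psi(z+t\xi)$. Taylor's formula yields $\int_\Omega(\nabla\phi_t-\xi)\cdot\nabla\psi=O(t)$. Every weak limit of $\nabla\phi_t$ in $L^q$ as $t\to0$ is therefore a gradient that solves the Neumann problem, and so it equals $\nabla\phi$. The bound passes to the limit.
\end{proof}

\end{document}
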